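# No wild solutions of the minimal surface system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Lipschitz weak solution of the minimal surface system, in any dimension and codimension, is real analytic on an open dense set. Only criticality under outer variations is assumed. We also prove that the associated differential inclusion contains no $T_N$ configuration and supports no nontrivial laminate. This answers two questions of Hirsch, Mooney and Tione. Finally, we prove the Lawson–Osserman conjecture, with full regularity, for orientation-preserving maps of $\mathbb R^n$ whose singular values satisfy $\lambda_i\lambda_j\ge\kappa>1/\sqrt2$ for $i\ne j$.

## 1. Introduction

For $X\in\mathbb R^{m\times n}$ put
$$g_X=I+X^TX,\qquad A(X)=\sqrt{\det g_X},\qquad \sigma(X)=A(X)g_X^{-1}.$$
Then $DA(X)=X\sigma(X)=A(X)(I+XX^T)^{-1}X$.

Let $\Omega\subset\mathbb R^n$ be open, $n\ge2$. A locally Lipschitz map $u:\Omega\to\mathbb R^m$ is a *weak solution* of the minimal surface system if
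$$\operatorname{div}DA(Du)=0\tag{1.1}$$
in distributions, with the divergence taken row by row. It is *stationary* if also $\operatorname{div}\sigma(Du)=0$. Smooth solutions are stationary. Lawson and Osserman conjectured in 1977 that every weak solution is stationary [LO, Conjecture 2.1].

Without stationarity, the monotonicity formula and Allard's theorem are unavailable. For general integrands, regularity then fails completely. Müller and Šverák [MS] and Székelyhidi [Sz] used $T_N$ configurations to construct Lipschitz, nowhere $C^1$ critical points of strongly quasiconvex and strongly polyconvex functionals.

### Previous results

* Weak solutions of class $C^1$ are analytic (Morrey; see [Mo], [LO, §2]). For $m=1$ all weak solutions are analytic, by De Giorgi–Nash theory.
* Stationary solutions are analytic outside a closed set of dimension at most $n-4$; see [Di]. The Lawson–Osserman cone shows that singularities do occur.
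* For $n=2$, Hirsch, Mooney and Tione proved that weak solutions are smooth [HMT1]. They also proved compactness of approximate solutions, and hence the absence of $T_N$ configurations [HMT2].
* For $n\ge3$ and $m\ge2$, the known results require additional hypotheses. These include closeness of $Du$ to the rank-one matrices [HMT1] and a rotation invariance condition [Di]. Tsai and Wang [TW] proved smoothness when the singular values satisfy $\lambda_i\lambda_j\le(r-1)^{-2}$ for $i\ne j$, where $r$ is the maximal rank. Their calibration also works under a bound of order $1/r$.
* $T_N$ configurations have been excluded in all dimensions when both the outer and the inner variation equations are imposed [DDKT], [HT].

Hirsch, Mooney and Tione raise two questions for $n\ge3$ in the introduction of [HMT1]. The first is whether there are wild, that is nowhere $C^1$, weak solutions. By analogy with harmonic maps they call this "tempting to conjecture", while noting that it is unclear what to expect. The second is whether the inclusion associated with (1.1) contains $T_N$ configurations. This is again stated as open in [HMT2] (October 2026). To my knowledge, it was not known whether a general weak solution has even one regular point.

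### New results

Both questions have a negative answer.

**Theorem A.** *For all $n$ and $m$, every locally Lipschitz weak solution of (1.1) is real analytic, and hence stationary, on an open dense subset of $\Omega$.*

The inclusion set and the wave cone of (1.1) are
$$\mathcal K=\{(X,DA(X)):X\in\mathbb R^{m\times n}\},\qquad \Gamma=\{(a\otimes\xi,D):|\xi|=1,\ D\xi=0\}.$$
Both are subsets of $\mathbb R^{m\times n}\times\mathbb R^{m\times n}$. A function is *$\Gamma$-convex* if it is convex on every line with direction in $\Gamma$.

A *laminate* is a compactly supported probability measure that satisfies Jensen's inequality for all continuous $\Gamma$-convex functions. This includes laminates of finite order and their weak limits with uniformly bounded supports.

A *$T_N$ configuration* (called $T_N'$ in [DDKT]) consists of $N\ge2$ distinct points
$$z_i=p+\gamma_1+\dots+\gamma_{i-1}+k_i\gamma_i,\qquad \gamma_i\in\Gamma,\quad \sum_i\gamma_i=0,\quad k_i>1.$$

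**Theorem B.** *For all $n$ and $m$, every laminate supported in $\mathcal K$ is a Dirac mass. In particular, $\mathcal K$ contains no $T_N$ configuration.*

We also prove the Lawson–Osserman conjecture for a class of maps whose slope and 2-dilation may be arbitrarily large. The threshold does not depend on the dimension.

**Theorem C.** *Let $m=n$ and $\kappa>1/\sqrt2$. Let $u$ be a locally Lipschitz weak solution. Suppose that almost everywhere $\det Du>0$ and the singular values of $Du$ satisfy $\lambda_i\lambda_j\ge\kappa$ for $i\ne j$. Then $u$ is real analytic in all of $\Omega$, and hence stationary.*

The full Lawson–Osserman conjecture is not proved here. Theorem A confines any failure of it to a closed nowhere dense set, but I do not show that this set has measure zero. Nor do I prove compactness of approximate solutions for $n\ge3$.

### Method

The starting point is M.-T. Wang's approach to Bernstein theorems [W]. He computes the Jacobian of the projection onto a fixed plane in singular value frames, and derives a minimum principle for it.

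A weak solution has no second fundamental form, so we first find an algebraic substitute for Wang's formula. It is a lower bound for a div–curl product, obtained from the singular values of the projection between two tangent planes (§2). This product becomes coercive at a plane which minimizes the Jacobian of the projection onto the *target* (§3). Theorems A and B follow from this. Theorem C also uses Wang's formula itself.

**Notation.** We use the Euclidean inner product and norm on matrices. The cofactor matrix satisfies $W^T\operatorname{cof}W=(\det W)I$, and $\operatorname{adj}W=(\operatorname{cof}W)^T$. We use Piola's identity $\operatorname{div}\operatorname{cof}D\psi=0$ for Lipschitz maps $\psi$. The mean of $f$ over $B$ is $(f)_B$.

## 2. An inequality for two planes

Put
$$S_X=Xg_X^{-1}X^T=I-(I+XX^T)^{-1},\qquad s_X(e)=\sqrt{e\cdot S_Xe}\quad(e\in\mathbb R^m).$$
Thus $s_X(e)$ is the length of the orthogonal projection of $(0,e)$ onto the graph of $X$.

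The matrix $F_X=\binom{I}{X}g_X^{-1/2}$ is an isometry from $\mathbb R^n$ onto that graph. In these frames, the orthogonal projection from the graph of $X$ to the graph of $P$ is
$$L=F_P^TF_X=g_P^{1/2}Wg_X^{-1/2},\qquad\text{where } W=I+g_P^{-1}P^T(X-P).$$
Its operator norm is at most $1$. Its Jacobian $d=\det L\in[-1,1]$ is Wang's function $*\Omega$ for the reference plane $\operatorname{graph}P$.

For $Y\in\mathbb R^{m\times n}$ define
$$q_{P,e}(X,Y)=\big[(X-PW)^Te\big]\cdot\big[(Y-DA(P)\operatorname{cof}W)^Te\big].\tag{2.1}$$
Note that
$$X-PW=(I+PP^T)^{-1}(X-P).\tag{2.2}$$
We abbreviate $q_{P,e}(X)=q_{P,e}(X,DA(X))$.

**Lemma 1.** *For all $X$, $P$ and $e$,*
$$q_{P,e}(X)\ge A(X)\,\big(s_X(e)-s_P(e)\big)\big(s_X(e)-d\,s_P(e)\big).\tag{2.3}$$
*If $s_P(e)=0$, then $q_{P,e}(X)=A(X)s_X(e)^2$. Moreover, as $X\to P$,*
$$q_{P,e}(X)=A(P)\big|g_P^{-1/2}(X-P)^T(I+PP^T)^{-1}e\big|^2+O(|X-P|^3).\tag{2.4}$$

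*Proof.* Let $a=g_X^{-1/2}X^Te$ and $a_0=g_P^{-1/2}P^Te$, so that $|a|=s_X(e)$ and $|a_0|=s_P(e)$. Since $W=g_P^{-1/2}Lg_X^{1/2}$, we have
$$(X-PW)^Te=g_X^{1/2}(a-L^Ta_0),\qquad \operatorname{adj}W=\frac{A(X)}{A(P)}\,g_X^{-1/2}(\operatorname{adj}L)\,g_P^{1/2}.$$
Also $DA(X)^Te=A(X)g_X^{-1/2}a$ and $DA(P)^Te=A(P)g_P^{-1/2}a_0$. Hence
$$\begin{aligned}\frac{q_{P,e}(X)}{A(X)}&=(a-L^Ta_0)\cdot\big(a-(\operatorname{adj}L)a_0\big)\\&=|a|^2-a\cdot(L^T+\operatorname{adj}L)a_0+d\,|a_0|^2.\end{aligned}\tag{2.5}$$
This gives the assertion for $s_P(e)=0$.

Write $L=U\operatorname{diag}(c_i)V^T$ with $U,V\in SO(n)$ and $c_i\in[-1,1]$. Put $c_i'=\prod_{j\ne i}c_j$. Then $c_ic_i'=d$ and
$$L^T+\operatorname{adj}L=V\operatorname{diag}(c_i+c_i')U^T.$$
Since
$$1+d\pm(c_i+c_i')=(1\pm c_i)(1\pm c_i')\ge0,$$
this matrix has operator norm at most $1+d$. So (2.5) is at least $|a|^2-(1+d)|a||a_0|+d|a_0|^2$, which proves (2.3).

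Finally, $I-L^TL=B^TB$, where $B=(I-F_PF_P^T)F_X=O(|X-P|)$. For $X$ near $P$ we have $d>0$, so we may take $c_i=1+O(|X-P|^2)$. Thus $L^T-\operatorname{adj}L=O(|X-P|^2)$. The first line of (2.5) therefore equals $|a-L^Ta_0|^2+O(|X-P|^3)$. Together with (2.2), this gives (2.4). ∎

## 3. Coercivity at a minimum of the Jacobian

Let $R\subset\mathbb R^{m\times n}$ be compact and nonempty. Choose a subspace $E\subset\mathbb R^m$ of least dimension for which the compact set
$$R_E=\{X\in R:\operatorname{im}X\subset E\}$$
is nonempty. Every $X\in R_E$ has image exactly $E$. So $S_X$ is positive definite on $E$ and zero on $E^\perp$.

Call $Z$ a *Jacobian minimizer* of $R$ if, for such an $E$, it minimizes $\det(S_X|_E)$ over $X\in R_E$. When $E=0$ this means $Z=0$. Jacobian minimizers always exist.

Given an orthonormal basis $e_1,\dots,e_m$ of $\mathbb R^m$ and positive numbers $b_0,\dots,b_m$, put
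$$Q_P(X,Y)=b_0\langle X-P,\,Y-DA(P)\rangle+\sum_{\alpha=1}^m b_\alpha\, q_{P,e_\alpha}(X,Y).\tag{3.1}$$

**Proposition 2.** *Let $Z$ be a Jacobian minimizer of $R$. One can choose the basis, the numbers $b_\alpha$, constants $c,\delta>0$ and a bounded open set $\mathcal U\supset R$ so that*
$$Q_P(X,DA(X))\ge c|X-P|^2\qquad\text{for all }X\in\mathcal U,\ |P-Z|\le\delta.\tag{3.2}$$

*Proof.* Let $k=\dim E$. Choose an orthonormal eigenbasis $e_\alpha$ of $S_Z$ whose first $k$ vectors span $E$. Set
$$f_1(X)=\sum_{\alpha\le k}\frac{q_{Z,e_\alpha}(X)}{s_Z(e_\alpha)^2},\qquad f_2(X)=\sum_{\alpha>k}q_{Z,e_\alpha}(X),$$
$$f_0(X)=\langle X-Z,\,DA(X)-DA(Z)\rangle.$$
By Lemma 1, $f_2\ge0$, and its zero set in $R$ is $R_E$. By (2.4), there are $c_0>0$ and an open ball $B$ centered at $Z$ such that
$$f_1+f_2\ge c_0|X-Z|^2\quad\text{on }B.\tag{3.3}$$

*Step 1: the sign on $R_E$.* Let $X\in R_E$, and put $r_\alpha=s_X(e_\alpha)/s_Z(e_\alpha)$ for $\alpha\le k$. Hadamard's inequality and the choice of $Z$ give
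$$\prod_{\alpha\le k}r_\alpha^2\ge\frac{\det(S_X|_E)}{\det(S_Z|_E)}\ge1.$$
By the arithmetic–geometric mean inequality, $\sum(r_\alpha-1)\ge0$. Therefore (2.3) yields
$$\frac{f_1(X)}{A(X)}\ge\sum_{\alpha\le k}(r_\alpha-1)(r_\alpha-d)=\sum_{\alpha\le k}(r_\alpha-1)^2+(1-d)\sum_{\alpha\le k}(r_\alpha-1)\ge0.$$

Suppose that $f_1(X)=0$. Then every $r_\alpha=1$, and equality holds in Hadamard's inequality. So $S_X$ is diagonal in our basis and equals $S_Z$. Hence $XX^T=ZZ^T$ and $A(X)=A(Z)$. It follows that
$$f_0(X)=A(Z)\big\langle X-Z,\,(I+ZZ^T)^{-1}(X-Z)\big\rangle,$$
which is positive unless $X=Z$.

*Step 2: the weights.* We use the following elementary fact twice. If $f\ge0$ and $h$ are continuous on a compact set, and $h>0$ on $\{f=0\}$, then $Kf+h>0$ for all large $K$.

By Step 1, $f_1+b_0f_0>0$ on $R_E\setminus B$ for all small $b_0>0$. Fix such a $b_0$ with $b_0|f_0|\le\frac12c_0|X-Z|^2$ on $B$. Then choose $K\ge1$ so that
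$$b_0f_0+f_1+Kf_2>0\quad\text{on }R\setminus B.$$
This fixes the weights in (3.1). By (3.3), the function $X\mapsto Q_Z(X,DA(X))$ is at least $\frac12c_0|X-Z|^2$ on $B$. It is therefore positive on $R\setminus\{Z\}$.

*Step 3: perturbation.* Keep the basis and the weights fixed. The function $Q_P(X,DA(X))$ is smooth in $(P,X)$. It vanishes to second order on $\{X=P\}$, because each summand is a product of two factors vanishing there. Its Hessian in $X$ is positive definite at $(Z,Z)$. Taylor's formula gives (3.2) for $P$ and $X$ in a small open ball $B'$ centered at $Z$.

For $P$ near $Z$, the function is bounded below by a positive constant on a bounded neighborhood of the compact set $R\setminus B'$. Let $\mathcal U$ be the union of this neighborhood and $B'$, and decrease $c$ if necessary. ∎

## 4. Proof of Theorem A

We first recall that $A$ satisfies the strict Legendre–Hadamard condition, uniformly on compact sets. Indeed, for $a\otimes\xi\ne0$ we have $A(P+t\,a\otimes\xi)=|v_0+tv_1|$ for two $n$-vectors $v_0,v_1$. The horizontal component of $v_0$ is $1$, that of $v_1$ is $0$, and $v_1\ne0$. So they are linearly independent, and the second derivative in $t$ is positive.

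**Proposition 3.** *Let $Z$ and $\mathcal U$ be as in Proposition 2. There is $\varepsilon>0$ with the following property. If $u$ is a weak solution in $B_r(x_0)$, $Du\in\mathcal U$ a.e., and*
$$\big(|Du-Z|^2\big)_{B_r(x_0)}\le\varepsilon^2,$$
*then $u$ is analytic near $x_0$.*

*Proof. Step 1: a Caccioppoli inequality.* Let $\ell$ be affine with $D\ell=P$ and $|P-Z|\le\delta$. For $X=Du$, the matrix $W$ is the gradient of $x+g_P^{-1}P^T(u-\ell)$. By (1.1) and Piola's identity, the fields
$$G_0=DA(Du)-DA(P),\qquad G_1=DA(Du)-DA(P)\operatorname{cof}W$$
are divergence free. They satisfy $|G_i|\le C|Du-P|$. By (2.1), (2.2) and (3.1),
$$Q_P(Du,DA(Du))=\sum_{i=0}^1\langle H_iD(u-\ell),\,G_i\rangle,$$
with the constant matrices $H_0=b_0I$ and $H_1=\big(\sum_\alpha b_\alpha e_\alpha\otimes e_\alpha\big)(I+PP^T)^{-1}$.

Test $\operatorname{div}G_i=0$ with $\eta^2H_i(u-\ell)$, where $\eta$ is a cutoff function. Adding the two identities and using (3.2), we get
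$$c\int\eta^2|Du-P|^2\le C\int|\eta||D\eta|\,|u-\ell|\,|Du-P|.$$
Hence, for concentric balls in the domain,
$$\int_{B_s}|Du-P|^2\le\frac{C}{s^2}\int_{B_{2s}}|u-\ell|^2.\tag{4.1}$$
The constant is independent of $u$ and $\ell$.

*Step 2: excess decay.* We use the standard blow-up argument, as in Evans [E]. Put $\mathcal E(B)=(|Du-(Du)_B|^2)_B$. We claim that there are $\tau\in(0,\frac14)$ and $\varepsilon_0>0$ such that
$$|(Du)_{B_s}-Z|\le\tfrac\delta2\ \text{ and }\ \mathcal E(B_s)\le\varepsilon_0^2\quad\Longrightarrow\quad\mathcal E(B_{\tau s})\le\tfrac14\mathcal E(B_s).\tag{4.2}$$

Suppose that for a given $\tau$ no $\varepsilon_0$ works. After rescaling, we obtain counterexamples $u_k$ on $B_1$ with excess $\varepsilon_k^2\to0$ and mean gradients $P_k\to P$. Put
$$v_k=\varepsilon_k^{-1}\big(u_k-(u_k)_{B_1}-P_kx\big).$$
A subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$ to some $v$ with $(|Dv|^2)_{B_1}\le1$. Since $\mathcal U$ is bounded,
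$$\varepsilon_k^{-1}\big(DA(Du_k)-DA(P_k)\big)=D^2A(P_k)Dv_k+O(\varepsilon_k|Dv_k|^2).$$
So $\operatorname{div}(D^2A(P)Dv)=0$. Interior estimates for constant coefficient Legendre–Hadamard systems give $|Dv|+|D^2v|\le C$ on $B_{1/2}$.

For large $k$ we may apply (4.1) to $u_k$ with slope $P_k+\varepsilon_kDv(0)$. This gives
$$\limsup_k\big(|Dv_k-Dv(0)|^2\big)_{B_\tau}\le C\tau^{-2}\big(|v-v(0)-Dv(0)x|^2\big)_{B_{2\tau}}\le C_1\tau^2,$$
with $C_1$ independent of $\tau$. This is a contradiction if $C_1\tau^2<\frac14$, and (4.2) follows.

*Step 3: iteration.* If $\varepsilon$ is small, (4.2) applies to $B_{r/2}(x)$ for every $x\in B_{r/2}(x_0)$. At the $j$-th iteration the mean gradient changes by at most $C2^{-j}\varepsilon$. So it stays within $\delta/2$ of $Z$, and (4.2) can be iterated indefinitely. Campanato's criterion gives $u\in C^{1,\alpha}$ near $x_0$ for some $\alpha>0$. By Morrey's theorem, $u$ is analytic there. ∎

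*Proof of Theorem A.* Let $B\Subset\Omega$ be any ball. Let $R$ be the essential range of $Du$ on $B$. This set is compact, and $Du\in R$ a.e. in $B$. Let $Z$ be a Jacobian minimizer of $R$, and let $\varepsilon$ be given by Proposition 3.

Since $Z\in R$, the set $\{x\in B:|Du(x)-Z|<\varepsilon/2\}$ has positive measure. It therefore contains a Lebesgue point $x_0$ of $Du$. Proposition 3 applies on a sufficiently small ball centered at $x_0$. Thus every ball meets the open set on which $u$ is analytic. ∎

## 5. Proof of Theorem B

*Step 1: each $Q_P$ is affine along $\Gamma$.* Replace $(X,Y)$ by $(X+t\,a\otimes\xi,\ Y+tD)$, where $D\xi=0$. Then $W$ becomes $W+t\,b\otimes\xi$ for some vector $b$. The matrix $\operatorname{cof}(W+t\,b\otimes\xi)$ is affine in $t$, and its product with $\xi$ does not depend on $t$.

So in (2.1), the first factor changes by $t$ times a multiple of $\xi$, while the second changes by $t$ times a vector orthogonal to $\xi$. The coefficient of $t^2$ vanishes. The same holds for the first term of (3.1), since $\langle a\otimes\xi,D\rangle=0$.

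*Step 2: laminates.* The gluing below is modeled on the locality arguments for rank-one convex hulls in [K].

Let $\nu$ be a laminate supported in $\mathcal K$, with barycenter $(\bar X,\bar Y)$. Let $R$ be the projection of its support to the first factor. Take $Z,Q_P,c,\delta$ from Proposition 2. For $\chi\in C_c^\infty(B_{\delta/2}(Z))$, choose $K$ with $Kc\ge\|D^2\chi\|_\infty$ and put
$$h(X,Y)=\max_{|P-Z|\le\delta}\big[\chi(P)+\langle D\chi(P),X-P\rangle-KQ_P(X,Y)\big].$$
This function is continuous, and it is $\Gamma$-convex by Step 1. It has two further properties.

* If $|X-Z|\le\delta$, then $h(X,Y)\ge\chi(X)$ for every $Y$. To see this, take $P=X$.
* On the support of $\nu$ we have $h(X,Y)\le\chi(X)$, by Taylor's formula and (3.2).

Define
$$f=h\ \text{ on }\{|X-Z|<\delta\},\qquad f=\max(h,0)\ \text{ on }\{|X-Z|>\delta/2\}.$$
By the first property, the two definitions agree on the overlap. Convexity along a line is a local property, so $f$ is $\Gamma$-convex. Moreover, $f\ge\chi(X)$ everywhere, with equality on the support of $\nu$. Jensen's inequality gives
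$$\chi(\bar X)\le f(\bar X,\bar Y)\le\int\chi(X)\,d\nu.$$
Applying this to $-\chi$ as well, we obtain equality.

Thus the first marginal of $\nu$ agrees on $B_{\delta/2}(Z)$ with the Dirac mass at $\bar X$. Since $Z$ is in the support of that marginal, $\bar X=Z$ and the marginal gives mass one to $Z$. As $\mathcal K$ is a graph, $\nu$ is a Dirac mass.

*Step 3: $T_N$ configurations.* Given such a configuration, put $p_i=p+\gamma_1+\dots+\gamma_{i-1}$. Then $p_{N+1}=p_1$, $z_i-p_i\in\Gamma$, and
$$p_{i+1}=(1-k_i^{-1})p_i+k_i^{-1}z_i.$$
For $\Gamma$-convex $f$ we get $f(p_{i+1})\le(1-k_i^{-1})f(p_i)+k_i^{-1}f(z_i)$.

Going once around the cycle and rearranging gives $f(p_1)\le\sum t_if(z_i)$. The weights $t_i>0$ sum to one and depend only on the $k_i$. Taking $f$ linear shows that $p_1=\sum t_iz_i$. So $\sum t_i\delta_{z_i}$ is a laminate which is not a Dirac mass. By Step 2, the points $z_i$ cannot all lie in $\mathcal K$. ∎

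## 6. Proof of Theorem C

From now on $m=n$. For $\det X>0$ let
$$J(X)=\frac{\det X}{A(X)}=\frac1{A(X^{-1})}=\sqrt{\det S_X}.$$
This is the Jacobian of the projection from the graph onto the target.

The plan is as follows. Proposition 3 gives regular points where $J(Du)$ is almost minimal. Wang's formula shows that $u$ is almost affine near these points. A doubling inequality then carries this flatness to the nearest singular point.

### 6.1. Wang's formula

The improvement of Wang's threshold from $1$ to $\sqrt2$ in the next lemma is known; see [DJX]. We include the short proof.

**Lemma 4.** *Let $u$ be a smooth solution satisfying the hypotheses of Theorem C, and let $\mathrm{II}$ be the second fundamental form of its graph. Then, on the graph,*
$$\Delta\log J(Du)\le-\Big(1-\frac1{\sqrt2\,\kappa}\Big)|\mathrm{II}|^2.$$

*Proof.* Locally the graph is also a graph over the target, with singular values $\mu_i=1/\lambda_i$. They satisfy $\mu_i\mu_j\le\gamma:=1/\kappa$ for $i\ne j$. In singular value frames, Wang's formula [W, §2] reads
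$$-\Delta\log J=|\mathrm{II}|^2+\sum_{i,k}\mu_i^2h_{iik}^2+2\sum_k\sum_{i<j}\mu_i\mu_jh_{ijk}h_{jik}.$$
Here $h_{ijk}=h_{ikj}$ are the components of $\mathrm{II}$, and the first index is normal.

The cross terms with a repeated index correspond to ordered pairs $i\ne j$. They satisfy
$$2\mu_i\mu_jh_{ijj}h_{jij}\ge-\tfrac{\gamma}{\sqrt2}\big(h_{ijj}^2+2h_{jij}^2\big).$$

For distinct $i,j,k$, write $a=h_{ijk}$, $b=h_{jik}$ and $c=h_{kij}$. Two of these have a nonnegative product, say $ab\ge0$. The three corresponding cross terms then sum to at least
$$-2\gamma|c|(|a|+|b|)\ge-\tfrac{\gamma}{\sqrt2}\cdot2(a^2+b^2+c^2).$$

The expressions $h_{ijj}^2+2h_{jij}^2$ and $2(a^2+b^2+c^2)$ are disjoint parts of $|\mathrm{II}|^2$. Summing proves the lemma. ∎

### 6.2. A doubling inequality

If $\det X>0$ and $M=X^{-1}$, then
$$\sigma(M)=(\det M)\,DA(X)X^T.\tag{6.1}$$
Suppose that an orientation-preserving weak solution $u$ has a Lipschitz local inverse $w$. Testing (1.1) with $\varphi\circ u$ and changing variables then gives $\operatorname{div}\sigma(Dw)=0$.

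Let $\mathcal M_\Lambda=\{M:\det M>0,\ |M|\le\Lambda,\ |M^{-1}|\le\Lambda\}$.

**Lemma 5.** *There are $\theta_0\in(0,1)$ and $C$, depending only on $n$ and $\Lambda$, with the following property. Let $w:B_{2r}\to\mathbb R^n$ be Lipschitz, with $Dw\in\mathcal M_\Lambda$ a.e. and $\operatorname{div}\sigma(Dw)=0$. Let $N\in\mathcal M_\Lambda$ satisfy $A(Dw)\le A(N)$ a.e. Then*
$$\int_{B_{(1+\theta_0)r}}\rho\le C\int_{B_r}\rho,\qquad\text{where }\rho=A(N)-A(Dw)+|Dw-N|^2.$$

Step 1 below is modeled on the doubling property of nonnegative adjoint solutions [FS].

*Proof.* By scaling, take $r=1$. Write $t=|y|$, $\xi=y/t$ and $f=w-Ny$. A subscript $\tau$ denotes restriction to $\xi^\perp$.

Let $\theta\in(0,\frac12)$ be chosen later; the constants below do not depend on it. Put
$$b=1+\theta,\qquad \omega(t)=(b-t)_+,\qquad \mathcal S=B_b\setminus B_1.$$
Fix a smooth cutoff $\chi(t)$ equal to $0$ for $t\le\frac12$ and to $1$ for $t\ge1$. Set
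$$E_0=\int_{B_1}\rho,\qquad E_1=\int_{\mathcal S}\omega|Df|^2,\qquad T^2=\int_{B_b\setminus B_{1/2}}|D_\tau f|^2.$$

*Step 1: tangential derivatives.* Write $M=Dw$. By the equation and Piola's identity, the field
$$G=\sigma(M)+\sigma(N)-\frac2{A(N)}\operatorname{cof}(I+N^TM)$$
is divergence free.

For a unit vector $\zeta$, choose an orthonormal basis $v_1,\dots,v_{n-1}$ of $\zeta^\perp$ and put $\pi(M)=\bigwedge_i(v_i,Mv_i)$. Then
$$\zeta\cdot\operatorname{cof}(I+N^TM)\zeta=\langle\pi(N),\pi(M)\rangle.$$
Since $\sigma(M)=\operatorname{cof}(g_M)/A(M)$, it follows that
$$\zeta\cdot G\zeta=\frac{|\pi(M)-\pi(N)|^2}{A(N)}+\Big(\frac1{A(M)}-\frac1{A(N)}\Big)|\pi(M)|^2.$$
We have $|\pi(M)|\ge1$, and the entries of $M|_{\zeta^\perp}$ are among the components of $\pi(M)$, up to sign. Hence
$$c\Big(A(N)-A(M)+\big|(M-N)|_{\zeta^\perp}\big|^2\Big)\le\zeta\cdot G\zeta\le C\rho.$$

Test $\operatorname{div}G=0$ with $-\chi\omega\xi$. The gradient of this field is symmetric and bounded. On $\mathcal S$ it equals $\xi\otimes\xi-\frac\omega t(I-\xi\otimes\xi)$. Therefore
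$$\int_{\mathcal S}\big(A(N)-A(Dw)+|D_\tau f|^2\big)\le C\int_{\mathcal S}\omega\rho+CE_0.$$
Since $\omega\le\theta$ on $\mathcal S$, for small $\theta$ we can absorb the term containing $A(N)-A(Dw)$ on the right. We obtain
$$T^2+\int_{B_b}\big(A(N)-A(Dw)\big)\le C(E_1+E_0).\tag{6.2}$$

*Step 2: a pointwise inequality.* Put $Z=N^{-1}$ and $F=\sigma(M)-\sigma(N)$, so that $|F|\le C|M-N|$. We claim that
$$-\big(Z(M-N)\xi\big)\cdot F\xi\ge c|M-N|^2-C|M-N|\,|(M-N)_\tau|.\tag{6.3}$$

First suppose that $M=N+a\otimes\xi$. Let $X=M^{-1}$ and $\beta=\det M/\det N=1+\xi\cdot Za>0$. Then
$$X-Z=-\beta^{-1}Za\otimes Z^T\xi,\qquad X^T\xi=\beta^{-1}Z^T\xi.$$
By (6.1), $F\xi=(\det N)(DA(X)-DA(Z))Z^T\xi$. So the left side of (6.3) equals
$$(\det M)\,\langle X-Z,\,DA(X)-DA(Z)\rangle.$$
This is at least $c|a|^2$, by the Legendre–Hadamard condition.

Next suppose that $|(M-N)_\tau|$ is below a small constant depending on $n$ and $\Lambda$. Then $M'=N+((M-N)\xi)\otimes\xi$ lies in $\mathcal M_{2\Lambda}$, and $|M-M'|=|(M-N)_\tau|$. The first case, applied to $M'$, gives (6.3).

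In the remaining case, (6.3) holds with a large $C$, because $|M-N|\le2\Lambda$.

*Step 3: radial derivatives.* For $\frac12\le t\le b$ define
$$\Phi(t\xi)=\int_t^b\omega(s)\,\partial_s\big[f(s\xi)\big]\,ds=-\omega(t)f(t\xi)+\int_t^bf(s\xi)\,ds.$$
This map is Lipschitz, vanishes at $t=b$, and satisfies $\partial_t\Phi=-\omega\,\partial_tf$. By the second expression and Cauchy–Schwarz,
$$|D_\tau\Phi|\le\omega|D_\tau f|+C\omega^{1/2}H(\xi),\qquad H(\xi)^2=\int_{1/2}^b|D_\tau f(s\xi)|^2ds.$$
Note that $\int_{\mathcal S}H^2\le C\theta T^2$. These bounds, and the first expression for $\Phi$, give
$$\int_{\mathcal S}|Df|\big(\omega|D_\tau f|+|D_\tau\Phi|\big)\le C\theta^{1/2}E_1^{1/2}T,\qquad \int_{B_1}|D(\chi\Phi)|^2\le C(E_0+E_1+T^2).$$

Now test $\operatorname{div}F=0$ with $\chi Z\Phi$, extended by zero. On $\mathcal S$, the radial part of the integrand is $\omega$ times the left side of (6.3). Hence
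$$E_1\le C\theta^{1/2}E_1^{1/2}T+CE_0^{1/2}(E_0+E_1+T^2)^{1/2}.$$
By (6.2),
$$E_1\le C\theta^{1/2}(E_1+E_0)+CE_0^{1/2}(E_1+E_0)^{1/2}.$$
Fixing $\theta$ small gives $E_1\le CE_0$. Since $\omega\ge\theta/2$ on $B_{1+\theta/2}$, this and (6.2) prove the lemma with $\theta_0=\theta/2$. ∎

### 6.3. Propagation of flatness

A Lipschitz map $v$ on a domain of $\mathbb R^n$ with $\det Dv\ge c>0$ a.e. is a nonconstant quasiregular map. We use the following standard facts about such maps [R, Chapters I–II], [V].

* The map $v$ is discrete and open, with positive local index at every point.
* Its branch set $\mathcal B_v$, where it fails to be a local homeomorphism, is closed and has measure zero. This set has topological dimension at most $n-2$, so its complement in the domain is connected.
* Local inverses are quasiconformal and obey the chain rule. In our situation they are therefore locally Lipschitz.

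**Lemma 6.** *Let $u_k$ be weak solutions on balls exhausting $\mathbb R^n$, with $u_k(0)=0$ and $Du_k\in\mathcal M_\Lambda$ a.e. Suppose that $Du_k\to Z$ in $L^2$ on some ball, where $Z$ is constant. Suppose also that $J(Du_k)\ge j_k$ a.e., where $j_k\to J(Z)$. Then a subsequence satisfies $Du_k\to Z$ in $L^2_{\rm loc}(\mathbb R^n)$.*

*Proof.* Pass to a subsequence with $u_k\to v$ locally uniformly. By weak continuity of the determinant, $\det Dv\ge c>0$ a.e.

Let $O$ be the set of points having a neighborhood on which $Du_k\to Z$ in $L^2$. It is open and nonempty. We will show that $\overline O\setminus\mathcal B_v\subset O$. Connectedness then gives $\mathbb R^n\setminus\mathcal B_v\subset O$. Since $\mathcal B_v$ is a null set and the gradients are bounded, this proves the lemma.

Let $p\in\overline O\setminus\mathcal B_v$. Choose a ball $U$ centered at $p$ such that $v$ is injective on $\overline U$, and a ball $V\Subset v(U)$ centered at $v(p)$. For large $k$ and all $y\in V$,
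$$\deg(u_k,U,y)=\deg(v,U,y)=1.$$
All local indices are positive, so $y$ has exactly one preimage under $u_k$ in $U$. We obtain inverses $w_k:V\to U$ with $Dw_k\in\mathcal M_\Lambda$ and $\operatorname{div}\sigma(Dw_k)=0$. They converge uniformly to $(v|_U)^{-1}$.

We have $A(Dw_k)\le1/j_k\to A(Z^{-1})$. Choose $t_k\to1$ so that $N_k=t_kZ^{-1}$ satisfies $A(N_k)\ge1/j_k$. Let $\rho_k$ be the function in Lemma 5 for $w_k$ and $N_k$, with $2\Lambda$ in place of $\Lambda$.

Let $O'\subset V$ be the open set of points near which $\rho_k\to0$ in $L^1$. Since $p\in\overline O$, a change of variables shows that $O'$ is nonempty.

Suppose that $O'\ne V$. Then there is a ball $B_r(y)\subset O'$ which touches $\partial O'$ and satisfies $B_{2r}(y)\subset V$. The $\rho_k$ are uniformly bounded, so $\int_{B_r(y)}\rho_k\to0$. Lemma 5 gives $B_{(1+\theta_0)r}(y)\subset O'$, a contradiction.

Thus $Dw_k\to Z^{-1}$ in $L^2_{\rm loc}(V)$. Changing variables back shows that $p\in O$. ∎

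### 6.4. Conclusion

Let $\Sigma$ be the relatively closed set of points near which $u$ is not analytic. Suppose that $x_0\in\Sigma$.

Near $x_0$, the gradient takes its values a.e. in a compact set $\mathcal C\subset\mathcal M_\Lambda$, for some $\Lambda$. Indeed, it is bounded, and $\lambda_i\lambda_j\ge\kappa$ then bounds its least singular value from below. Put
$$j=\lim_{r\to0}\ \operatorname*{ess\,inf}_{B_r(x_0)}J(Du),\qquad R=\{X\in\mathcal C:J(X)\ge j\}.$$

Every $Z\in R$ with $J(Z)=j$ is a Jacobian minimizer of $R$, with $E=\mathbb R^n$. By compactness, for each open $\mathcal U\supset R$ we have $Du\in\mathcal U$ a.e. in some neighborhood of $x_0$. So for each such $Z$, Proposition 3 is available on all balls contained in a sufficiently small neighborhood of $x_0$.

Choose Lebesgue points $x_k\to x_0$ of $Du$ such that $Du(x_k)$ converges and $J(Du(x_k))\to j$. By Proposition 3, $x_k\notin\Sigma$ for large $k$. Thus $r_k=\operatorname{dist}(x_k,\Sigma)$ is positive and tends to zero. Define
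$$u_k(x)=\frac{u(x_k+r_kx)-u(x_k)}{r_k},\qquad |x|<r_k^{-1/2}.$$
Each $u_k$ is analytic in $B_1$ and has a singular point $p_k\in\partial B_1$. The essential infimum $j_k$ of $J(Du_k)$ over its domain tends to $j$.

On $B_1$, the function $\phi_k=\log(J(Du_k)/j_k)$ is nonnegative, and $\phi_k(0)\to0$. By Lemma 4, it is a supersolution for the uniformly elliptic operator $\operatorname{div}(\sigma(Du_k)\nabla\,\cdot\,)$. The weak Harnack inequality [GT, Theorem 8.18] gives
$$\int_{B_{1/2}}\phi_k\le C\phi_k(0)\to0.$$

Take a nonnegative $\eta\in C_c^\infty(B_{1/2})$ with $\eta=1$ on $B_{1/4}$. The coordinate functions of a smooth minimal graph are harmonic, so $\Delta\eta=g^{il}\partial_i\partial_l\eta$ is bounded uniformly in $k$. Also $|D^2u_k|\le C|\mathrm{II}|$. Multiply the inequality of Lemma 4 by $\eta$ and integrate by parts on the graph. This gives
$$\int_{B_{1/4}}|D^2u_k|^2\le C\int_{B_{1/2}}\phi_k\to0.$$

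By Poincaré's inequality, a subsequence satisfies $Du_k\to Z$ in $L^2(B_{1/4})$ for a constant matrix $Z\in\mathcal C$. Since $\phi_k\to0$ in $L^1(B_{1/2})$, we have $J(Z)=j$.

By Lemma 6, a further subsequence satisfies $Du_k\to Z$ in $L^2(B_2)$. For large $k$, Proposition 3 therefore applies to $u_k$ on $B_1(p_k)$. It shows that $u_k$ is analytic near $p_k$, a contradiction. Hence $\Sigma=\emptyset$. ∎
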